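\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathpazo}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Hol}{\mathrm{Hol}}

\title[Cycle spaces and maps onto Fano manifolds]{Ineffectivity on cycle spaces\\
and\\
rigidity of maps onto Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a Fano manifold of Picard number one which is not a projective space, and let $f:Y\to X$ be a surjective holomorphic map from a compact complex variety. It is shown that every section of $f^*T_X$ is the pull-back of a vector field on $X$. Consequently the deformations of $f$ are unobstructed, all of them come from $\Aut(X)$, and every action of a connected group on $Y$ descends to $X$. This proves the target rigidity conjecture of Hwang and Mok. In the case which had remained open, $X$ is covered by immersed projective spaces with trivial normal bundle. Multivalued vector fields act on the space of these cycles, and the main point is that the ineffectivity of this action vanishes.
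\end{abstract}

\maketitle

\section{Introduction}

In all that follows $X$ is an $n$-dimensional Fano manifold of Picard number one. Such a manifold is simply connected, its nonzero effective divisors are ample, and the classes of any two of its curves are proportional. Let $Y$ be a reduced and irreducible compact complex space. The holomorphic maps from $Y$ to $X$ are the points of a complex space $\Hol(Y,X)$ whose Zariski tangent space at $f$ is $H^0(Y,f^*T_X)$ (\cite{D}). We are concerned with the deformations of a \emph{surjective} map $f$. The obvious ones are the compositions $a\circ f$ with $a$ in the identity component $\Aut(X)^\circ$.

For $X=\PP_n$ there are usually many others, because the sections which define $f$ can be moved in their complete linear system. The \emph{target rigidity conjecture}, which grew out of the work of Hwang and Mok (see \cite{HM2,HM3,Hw2,Hw3}), asserts that projective space is the only exception. We prove it in its strong, infinitesimal form.

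\begin{theorem}\label{main}
If $X\not\cong\PP_n$ and $f:Y\to X$ is surjective, then
$$
H^0(Y,f^*T_X)=f^*H^0(X,T_X)\,.
$$
\end{theorem}

The earlier results are formulated in terms of the variety $\mathcal V_x\subset\PP(T_xX)$ of tangent directions of minimal rational curves through a general point $x$. Hwang and Mok showed that deformations of finite maps onto $X$ come from automorphisms if $\mathcal V_x$ is finite (\cite{HM2}) or is not a union of linear subspaces (\cite{HM3}). In these two cases Theorem \ref{main} is due to Hwang (\cite{Hw3}). There remains the case where $\mathcal V_x$ is a union of linear subspaces of positive dimension. To our knowledge the conjecture was known there only under the additional hypothesis that all surfaces in $X$ have proportional homology classes (\cite{Hw2}). This case does occur for $X\not\cong\PP_n$. The varieties of reductions of dimensions $6$, $12$ and $24$ which were studied by Iliev and Manivel (\cite{IM}) are examples. For targets which are not uniruled, the deformations of surjective maps are described in \cite{HKP}.

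Our approach resembles Huckleberry's determination of the automorphism group of a flag domain (\cite{Hu}). He lets the automorphisms act on a space of compact cycles. By passing from one cycle to those which meet it, he controls the \emph{ineffectivity} of this action, and he shows that it is finite unless the cycles are the fibers of a fibration. For multivalued vector fields we arrive at the same alternative. The hyperbolicity of the cycle space, which in \cite{Hu} is the source of finite-dimensionality, is not needed in our compact setting.

In the remaining case $X$ is covered by immersed projective spaces with trivial normal bundle, and these are our cycles. A finite number $m$ of them pass through a general point, and $m=1$ only for $X=\PP_n$. On a suitable Galois cover of $X$ they separate into $m$ families, and a multivalued vector field acts on each of the $m$ cycle spaces. The difference of two branches which come together along a divisor acts trivially on one of these spaces. Up to this point, which is reached in \S2 and \S3, the arguments are adapted from \cite{A,HM2,HM3,Hw2,Hw3}.

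The new step is Theorem \ref{vanishing}: for $m\ge2$ no nonzero field acts trivially on a cycle space. We show that such a field would be a translation along lines in the cycles. Monodromy then forces at least three translations from different families into a two-dimensional Abelian Lie algebra. The integral curves of a general element of this algebra are rational, of degree at most $3/2$ times that of a line, and a count of their infinitesimal deformations gives a contradiction.

In \S5 we deduce a complete description of the deformations of $f$.

\begin{theorem}\label{component}
If $X\not\cong\PP_n$ and $f:Y\to X$ is surjective, then $a\mapsto a\circ f$ is an isomorphism of $\Aut(X)^\circ$ onto the connected component of $f$ in $\Hol(Y,X)$. In particular this component is reduced and smooth.
\end{theorem}

It follows that $f$ is equivariant for every connected complex Lie group which acts on $Y$ (Corollary \ref{equivariance}). This extends to arbitrary group actions the known results on smooth images of Picard number one of flag manifolds (\cite{HM1}) and of toric varieties (\cite{OW}).

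\section{Reduction to linear cycles}

Here we restate Theorem \ref{main} in terms of Galois covers and show that a counterexample would be covered by projective spaces. The word \emph{general} always refers to the Zariski topology.

\subsection*{Multivalued vector fields}
By a \emph{cover} we mean a finite Galois morphism $g:Z\to X$ with $Z$ normal and irreducible. Let $\Gamma$ be its Galois group and $R\subset X$ its reduced branch divisor. By purity of the branch locus $g$ is \'etale on $Z^\circ:=g^{-1}(X\setminus R)$. Thus the elements of the finite-dimensional space
$$
\Sigma:=H^0(Z,g^*T_X)
$$
can be regarded as vector fields on $Z^\circ$. We write $\exp(t\sigma)$ for their local flows. The group $\Gamma$ acts on $\Sigma$ by $(\gamma\sigma)(z)=\sigma(\gamma^{-1}z)$, and the invariants are the vector fields on $X$.

To prove Theorem \ref{main} it is enough to show that for $X\not\cong\PP_n$ this action is always trivial. Indeed, a section of $f^*T_X$ can be lifted to the normalization of $Y$, pushed down to the Stein factorization, and then lifted to a Galois closure. If the result is invariant, then the original section comes from $X$.

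For a prime divisor $D\subset Z$ let $\Gamma_D$ be its \emph{inertia group}, the subgroup which fixes $D$ pointwise. We call $D$ a \emph{ramification divisor} if $\Gamma_D\neq1$, i.e., if $g(D)\subset R$. Near a general point of $D$ there are coordinates in which $D=\{z_1=0\}$ and
\begin{equation}\label{local}
g(z_1,z_2,\ldots,z_n)=(z_1^{|\Gamma_D|},z_2,\ldots,z_n)\,.
\end{equation}
The group $\Gamma_D$ is cyclic and multiplies $z_1$ by roots of unity. Since $X$ is smooth and simply connected, the inertia groups generate $\Gamma$. Note that for $\gamma\in\Gamma_D$ and $\sigma\in\Sigma$ the section $\gamma\sigma-\sigma$ vanishes along $D$.

\subsection*{Minimal rational curves}
Let $\mathcal K$ be a component of the space of rational curves in $X$ whose members cover a dense subset and have minimal degree subject to this condition. Write their anticanonical degree as $k+1$, so that $k\ge1$. For general $x\in X$ let $\mathcal K_x$ be the normalization of the space of members through $x$. We use the following facts.
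\begin{enumerate}
\item $\mathcal K_x$ is smooth and projective, of pure dimension $k-1$. A general member $c:\PP_1\to X$ of any of its components satisfies
$c^*T_X\cong\mathcal O(2)\oplus\mathcal O(1)^{k-1}\oplus\mathcal O^{n-k}$ (\cite{Hw1}, \S1). We denote the sum of the positive summands by $T_c^+$.
\item The map $\mathcal K_x\to\PP(T_xX)$ which sends a curve to its tangent direction is a finite morphism (\cite{K}), and it is the normalization of its image $\mathcal V_x$ (\cite{HM3}).
\item The projective tangent space of $\mathcal V_x$ at the direction of a general member $c$ is $\PP(T^+_{c,x})$ (\cite{Hw1}, \S1).
\item Suppose that the components of $\mathcal V_x$ are linear. Then there are a $\PP_k$-bundle $\nu:\mathfrak X\to\mathcal C$ over a smooth variety and a dominant, generically finite morphism $\mu:\mathfrak X\to X$ which maps a general line in a general fiber birationally onto a member of $\mathcal K$ (\cite{A}, \S3; \cite{Hw2}, \S2).
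\end{enumerate}

The next statement is the known nonlinear case of Theorem \ref{main} (\cite{Hw3}, compare \cite{A,HM3}). Its proof is short and we include it.

\begin{proposition}\label{linear}
If for some cover $\Gamma$ acts nontrivially on $\Sigma$, then the components of $\mathcal V_x$ are linear.
\end{proposition}

\begin{proof}
Some inertia group $\Gamma_D$ acts nontrivially, and so there is a nonzero $\delta\in\Sigma$ which vanishes along $D$. Since $x$ is general, $\delta$ has no zero in $g^{-1}(x)$. Let $c$ be a general member of a component of $\mathcal K_x$. It meets the ample divisor $g(D)$. Hence $\PP_1\times_XZ$ has an irreducible component, dominating $\PP_1$, on which $\delta$ has a zero. On this curve the image of $\delta$ in the pull-back of the trivial bundle $c^*T_X/T_c^+$ is constant, and therefore zero. Thus $T^+_{c,x}$ contains one of the finitely many vectors $\delta(z)$, $z\in g^{-1}(x)$.

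By (3), for each component $S$ of $\mathcal V_x$ there is a point which lies on the general tangent space of $S$. This means that $S$ is a cone with that point as a vertex. Let $A$ be the graded coordinate ring of $S$ in an affine chart centered at the vertex. By (1) and (2) its normalization $\tilde A$ is regular, and is therefore a polynomial ring in homogeneous variables of positive degree. The degree one part $A_1$ of $A$ consists of linear combinations of the variables of degree one. Since $A_1$ generates $A$ and $\tilde A$ is finite over $A$, the origin is the only common zero of $A_1$. Thus $A_1$ is the span of all of the variables, $A=\tilde A$, and $S$ is linear.
\end{proof}

\subsection*{The cycle space}
We need the family in (4) in the following form.

\begin{proposition}\label{family}
If the components of $\mathcal V_x$ are linear, then the $\PP_k$-bundle $\nu:\mathfrak X\to\mathcal C$ can be chosen so that $\mu$ is \'etale and, for general $x\in X$, the subspaces $d\mu(\ker d\nu_u)$, $u\in\mu^{-1}(x)$, are pairwise distinct. If $\mu$ has degree one, then $X\cong\PP_n$.
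\end{proposition}

\begin{proof}
Both $-K_{\mathfrak X}$ and $-\mu^*K_X$ have degree $k+1$ on the lines in the fibers of $\nu$. Hence the ramification divisor of $\mu$ misses the general fiber, and after shrinking $\mathcal C$ the map $\mu$ is \'etale. Each fiber is then an \'etale cover of the normalization of its image. Every automorphism of $\PP_k$ has a fixed point, so this cover is an isomorphism.

Now replace $\mathcal C$ by a small dense open subset of its image in the Chow variety of $X$, and $\mathfrak X$ by the normalized universal family. The fibers are still projective spaces, and $\mu$ is \'etale by the same argument as before. Different points over a general $x$ now belong to different cycles. The foliations which they define near $x$ are therefore different, and since $x$ is general, so are their tangent spaces at $x$.

If $\mu$ has degree one, then it is an open embedding. A hypersurface in $\mathcal C$ would give a divisor in $X$ which misses the general fiber of $\nu$. Hence $\mathcal C$ is a point and $X\cong\PP_n$.
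\end{proof}

\section{The action on the cycle spaces}

In this section and the next we fix a family as in Proposition \ref{family} and put $m:=\deg\mu$. We also fix a cover $g:Z\to X$ whose function field contains that of $\mathfrak X$.

By Zariski's Main Theorem $\mathfrak X$ is an open subset of the normalization of $X$ in $\CC(\mathfrak X)$. The $m$ embeddings of $\CC(\mathfrak X)$ in $\CC(Z)$ over $\CC(X)$ therefore define finite maps
$$
\pi_i:Z_i\to\mathfrak X,\qquad \mu\circ\pi_i=g,\qquad i=1,\ldots,m,
$$
on dense open subsets $Z_i$ of $Z$. The group $\Gamma$ acts transitively on the indices by $\pi_{\gamma i}=\pi_i\circ\gamma^{-1}$, and $\pi_i$ is the quotient by the stabilizer of $i$.

The map $\nu_i:=\nu\circ\pi_i$ is proper. The connected components of its fibers are called \emph{$i$-cycles}. They are projective, and they are parameterized by the base $\mathcal C_i$ of the Stein factorization of $\nu_i$, which is irreducible. A general $i$-cycle is normal and irreducible. Since $\mu$ is \'etale, on $Z_i$ we have an exact sequence
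\begin{equation}\label{sequence}
0\to\mathcal F_i\to g^*T_X\to\nu_i^*T_{\mathcal C}\to0,
\qquad \mathcal F_i:=\pi_i^*T_{\mathfrak X/\mathcal C}\,.
\end{equation}
On every $i$-cycle its first term is ample and its last term is trivial. On $Z_i\cap Z^\circ$ we regard $\mathcal F_i$ as the foliation by $i$-cycles.

The image of $\sigma\in\Sigma$ in $\nu_i^*T_{\mathcal C}$ is constant on each $i$-cycle. Thus $\sigma$ induces a rational vector field on $\mathcal C_i$, and the local flow of $\sigma$ maps leaves of $\mathcal F_i$ to leaves. The \emph{ineffectivity} of this action on the $i$-th cycle space is
$$
I_i:=\{\sigma\in\Sigma\,;\ \sigma|_{Z_i}\text{ is a section of }\mathcal F_i\}\,.
$$
Since $\gamma I_i=I_{\gamma i}$, these spaces all have the same dimension.

\subsection*{Separation of the families}
The first assertion of the following lemma is due to Hwang (\cite{Hw2}, \S2).

\begin{lemma}\label{separation}
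If $i\neq j$, then $\mathcal F_i\cap\mathcal F_j=0$ at a general point of $Z$. Consequently $I_i\cap I_j=0$ and $[I_i,I_j]=0$.
\end{lemma}

\begin{proof}
Otherwise the fibers of $(\nu_i,\nu_j)$ have positive dimension, so that the $i$-cycle and the $j$-cycle through a general point $z$ share a projective curve through $z$. On this curve $\mathcal F_i$ is ample and $g^*T_X/\mathcal F_j$ is trivial. The natural map from the first bundle to the second is therefore zero. Thus $\mathcal F_i$ and $\mathcal F_j$ agree at $z$, contrary to Proposition \ref{family}.

The elements of $\Sigma$ preserve both foliations. Hence the bracket of a field in $I_i$ with a field in $I_j$ is tangent to both, and so it vanishes.
\end{proof}

\subsection*{Incidence with divisors}
Let $D\subset Z$ be a prime divisor. The $i$-cycles which meet $D$ form a closed subvariety of $\mathcal C_i$. We say that $i$ is \emph{incident} to $D$ if this subvariety is all of $\mathcal C_i$.

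\begin{lemma}\label{incidence}
At least one index is incident to $D$. If $i$ is incident to $D$ and $\gamma\in\Gamma_D$, then $\gamma i=i$ and $(\gamma-1)\Sigma\subset I_i$.
\end{lemma}

\begin{proof}
Since $g(D)$ is ample, every $1$-cycle meets a $\Gamma$-translate of $D$. By the irreducibility of $\mathcal C_1$ some translate $\gamma_0D$ meets all of them, and then $\gamma_0^{-1}1$ is incident to $D$.

Suppose that $i$ is incident to $D$ and $\gamma\in\Gamma_D$. The maps $\pi_i$ and $\pi_i\circ\gamma^{-1}$ are lifts of $g$ through the \'etale map $\mu$ which agree on the nonempty set $D\cap Z_i$. Hence they are equal. For $\sigma\in\Sigma$ the section $\gamma\sigma-\sigma$ has a zero on every $i$-cycle. Its image in $\nu_i^*T_{\mathcal C}$, being constant on these cycles, is zero.
\end{proof}

\section{Vanishing of the ineffectivity}

By Lemma \ref{incidence}, the action of $\Gamma$ on $\Sigma$ is trivial as soon as the spaces $I_i$ vanish. The purpose of this section is to show that they do.

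\begin{theorem}\label{vanishing}
If $m\ge2$, then $I_i=0$ for all $i$.
\end{theorem}

We assume until the end of the section that $m\ge2$ and that the $I_i$ are nonzero. An element of $\Gamma$ which acts trivially on $\Sigma$ stabilizes each $I_i$. By Lemma \ref{separation} it then fixes each index. Dividing $Z$ by the kernel of the action therefore changes neither $\Sigma$ nor the $I_i$, and the maps $\pi_i$ descend to the quotient. So we may also assume that \emph{$\Gamma$ acts faithfully on $\Sigma$}. Lemmas \ref{separation} and \ref{incidence} now show that exactly one index is incident to each ramification divisor. Note that $R\neq0$, because $m\ge2$.

\subsection*{The action of the inertia groups}
Monodromy transports the ineffectivity from one family of cycles to another.

\begin{lemma}\label{transport}
Let $D$ be a ramification divisor with incident index $i$, and let $1\neq\gamma\in\Gamma_D$. Then there is an index $j\neq i$ such that $\gamma-1:I_j\to I_i$ is an isomorphism. In particular, $\gamma$ fixes no nonzero vector of $I_i$.
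\end{lemma}

\begin{proof}
Suppose first that $\gamma$ moves an index $j$. By Lemma \ref{incidence} both $j$ and $\gamma j$ differ from $i$. The map $\gamma-1:I_j\to I_i$ is injective because $I_j\cap I_{\gamma j}=0$, and hence it is bijective. It also follows that $I_i\subset I_j+I_{\gamma j}$.

The inertia groups generate $\Gamma$, which is transitive on $m\ge2$ indices. So the situation just considered occurs for at least one pair $(D,\gamma)$. Using transitivity again, we obtain
\begin{equation}\label{dependent}
I_l\subset\sum_{j\neq l}I_j\qquad\text{for every index } l\,.
\end{equation}
Now suppose that the given $\gamma$ fixes every index. For $j\neq i$ we then have $(\gamma-1)I_j\subset I_i\cap I_j=0$. By \eqref{dependent} $\gamma$ acts trivially on $I_i$ as well, and thus $(\gamma-1)^2=0$ on $\Sigma$. Since $\gamma$ has finite order, it acts trivially on $\Sigma$, contrary to faithfulness.

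Finally, $I_i$ is the image of the semisimple operator $\gamma-1$ and therefore meets its kernel only in $0$.
\end{proof}

\begin{lemma}\label{logarithmic}
Let $D$ be a ramification divisor and $\delta\in I_i$. In the coordinates \eqref{local} at a general point of $D$ write
$$
\delta=a_1\,z_1\frac{\partial}{\partial z_1}+a_2\frac{\partial}{\partial z_2}+\ldots+a_n\frac{\partial}{\partial z_n}\,.
$$
Then the functions $a_l$ are holomorphic. If $i$ is incident to $D$, they all vanish on $D$.
\end{lemma}

\begin{proof}
Since $\delta$ is a section of $g^*T_X$, the functions $a_2,\ldots,a_n$ are holomorphic and $a_1$ has at most a pole along $D$. If it does have a pole, then near a general point of $D$ the field $\delta/(a_1z_1)$ is holomorphic and transversal to $D$. Its integral curves through the points of $D$ fill an open set. Each of them which meets $Z_i$ lies in an $i$-cycle, because $i$-cycles are closed in $Z$. Hence $i$ is incident to $D$. This proves the lemma for the indices which are not incident to $D$.

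Let $i$ be the incident index and $1\neq\gamma\in\Gamma_D$. By Lemma \ref{transport} we have $\delta=\gamma\delta'-\delta'$ with $\delta'\in I_j$ and $j\neq i$. The coefficients of $\delta'$ have just been shown to be holomorphic. Since $\gamma$ fixes the fields $z_1\partial/\partial z_1,\partial/\partial z_2,\ldots,\partial/\partial z_n$ and every point of $D$, the coefficients of $\delta$ are holomorphic and vanish on $D$.
\end{proof}

\subsection*{Ineffective fields as translations}
Two integers govern the rest of the argument. Let $r$ be the degree of $\mu^*R$ on a line in a fiber of $\nu$, and let $q$ be the largest order of an inertia group.

\begin{proposition}\label{translations}
We have $k\ge2$ and $2\le r\le q$. If $0\neq\delta\in I_i$ and $z\in Z$ is general, then the germ
$$
t\mapsto\pi_i(\exp(t\delta)z)
$$
extends to an isomorphism of $\PP_1$ onto a line in a fiber of $\nu$, and only $t=\infty$ is mapped into $\mu^{-1}(R)$. If $q=r$, then the image of $\infty$ depends only on $\delta$ and on the $i$-cycle through $z$.
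\end{proposition}

\begin{proof}
Let $Q$ be a general $i$-cycle and $\pi:Q\to P$ the restriction of $\pi_i$, where $P$ is the corresponding fiber of $\nu$. We regard $P$ as the space of lines in $E=\CC^{k+1}$. Since $\mu$ is \'etale and $P$ is general, the divisor $R_P:=\mu^*R|_P$ is reduced. Let $F$ be its equation, a form of degree $r\ge1$ on $E$.

The map $\pi$ is \'etale over $P\setminus R_P$. A general point of a component of $\pi^{-1}(R_P)$ is a general point of a ramification divisor $D$ to which $i$ is incident. There the coordinates \eqref{local} can be chosen so that $z_{k+1},\ldots,z_n$ come from $\mathcal C$. Thus the ramification index of $\pi$ along this component is $|\Gamma_D|$, which lies between $2$ and $q$. The complement of a hyperplane is simply connected, and therefore $r\ge2$.

A local vector field on $P$ which is tangent to $R_P$ has a unique lift to a local section of $E\otimes\mathcal O(1)$ which annihilates $F$. To obtain it, take any lift $\xi$ and subtract $\xi F/rF$ times the Euler field. This operation is linear over $\mathcal O_P$. By Lemma \ref{logarithmic} and the normality of $Q$, it turns each $\delta\in I_i$ into a section
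$$
s_\delta\in E\otimes H^0(Q,\pi^*\mathcal O(1))
$$
which vanishes on $\pi^{-1}(R_P)$ and satisfies $dF(s_\delta)=0$. If $s$ is a nonzero coordinate of $s_\delta$, then the bound on the ramification indices gives
\begin{equation}\label{root}
s^q/\pi^*F\in H^0(Q,\pi^*\mathcal O(q-r))\,.
\end{equation}
Hence $q\ge r$. If $q=r$, then the sections \eqref{root} are constants. In that case the coordinates of $s_\delta$ are constant multiples of a single section, so that the direction of $s_\delta$ in $E$ is constant on $Q$.

For general $p\in P$ and $z\in\pi^{-1}(p)$, consider the subspace of $E$ which is spanned by the directions of the $s_\delta(z)$, $\delta\in I_i$. It depends only on $p$, because the stabilizer of $i$ preserves $I_i$ and is transitive on the fibers of $\pi_i$. Over a general line $L\subset P$ these subspaces extend to a subbundle
$$
\mathcal E=\bigoplus_l\mathcal O(e_l)\subset E\otimes\mathcal O_L,\qquad e_l\le0\,.
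$$
On an irreducible curve in $Q$ over $L$ the $s_\delta$ are sections of $\pi^*\mathcal E(1)$. They generate this bundle generically and vanish over $L\cap R_P$. Therefore $e_l+1>0$ for all $l$. So every $e_l$ is zero and $\mathcal E$ is a constant subbundle. As two general points of $P$ lie on a general line, our subspace is a fixed nonzero subspace $E_0$ of $E$.

The equations $dF(s_\delta)=0$ now say that $F$ is invariant under translation by $E_0$. Thus $F$ is a reduced form of degree at least two on $E/E_0$. It follows that $\dim E/E_0\ge2$, and hence $k\ge2$.

Finally, let $z\in Q$ lie over $[v]$, where $F(v)\neq0$. The map $v+E_0\to P\setminus R_P$ has a lift to $Q$ which sends $v$ to $z$. By means of this lift $s_\delta$ becomes an entire map $v+E_0\to E_0$. By \eqref{root} it satisfies
$$
|s_\delta(v')|^q\le C\,|F(v')|\,|v'|^{q-r}=C\,|F(v)|\,|v'|^{q-r}\,.
$$
Its growth is less than linear, and so it is a constant $e\in E_0$. Consequently the integral curve of $\delta$ through $z$ projects to $t\mapsto[v+te]$. For general $z$ we have $e\neq0$. Since $F(e)=0$ and $F(v+te)=F(v)\neq0$, this is a line which meets $R_P$ only at $t=\infty$. Its value there is the direction $[e]$ of $s_\delta$, which for $q=r$ is constant on $Q$.
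\end{proof}

\subsection*{A plane of translations}
An inertia group of maximal order places many of these translations in a single two-dimensional space.

\begin{lemma}\label{plane}
There are a two-dimensional Abelian Lie algebra $\mathfrak a\subset\Sigma$ and pairwise linearly independent vectors $\delta_0,\ldots,\delta_q\in\mathfrak a$, each of which lies in one of the spaces $I_l$. Moreover $\delta_0\in I_i$ and $\delta_q\in I_j$ with $i\neq j$.
\end{lemma}

\begin{proof}
Let $\gamma$ generate an inertia group $\Gamma_D$ of order $q$, and let $i$ be incident to $D$. Choose an eigenvector $\delta_0\in I_i$ of $\gamma$. By Lemma \ref{transport}, applied to the powers of $\gamma$, its eigenvalue $\zeta$ is a primitive $q$-th root of unity. The same lemma gives $j\neq i$ and $\delta\in I_j$ with $(\gamma-1)\delta=(\zeta-1)\delta_0$. By Lemma \ref{separation} the fields $\delta_0$ and $\delta$ are independent and commute. Let $\mathfrak a$ be their span. The vector $\eta:=\delta-\delta_0$ is fixed by $\gamma$, and we put
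$$
\delta_l:=\gamma^l\delta=\eta+\zeta^l\delta_0\in I_{\gamma^lj},\qquad l=1,\ldots,q\,.\qedhere
$$
\end{proof}

\medskip\noindent
{\it Proof of Theorem \ref{vanishing}.}
Choose $b\ge1$ so that $bR$ is very ample. Embed $X$ in $\PP_N$ in such a way that the hyperplane at infinity cuts out $bR$, and let $\Phi:Z^\circ\to X\setminus R\subset\CC^N$ be the restriction of $g$. A nonconstant morphism $\varphi:\PP_1\to X$ with $\varphi(\CC)\cap R=\emptyset$ is given by a polynomial map $\CC\to\CC^N$ of degree $b\deg\varphi^*R$, and $\varphi(\infty)$ is the direction of its leading coefficient. Put $h:=br$. For the fields of Lemma \ref{plane}, Proposition \ref{translations} states that
\begin{equation}\label{nilpotent}
\delta_l^{\,h+1}\Phi=0,\qquad \delta_l^{\,h}\Phi\not\equiv0,\qquad l=0,\ldots,q\,.
\end{equation}

Since $\mathfrak a$ is Abelian, it follows that for $z\in Z^\circ$ the germ
$$
p_z(w):=\Phi(\exp(w)z)
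$$
is a polynomial in $w\in\mathfrak a$. It maps all of $\mathfrak a$ to $X\setminus R$, and its coefficients are regular functions of $z$. Let $d\ge h$ be its degree for general $z$, and let $p_z^{(d)}$ be its homogeneous part of degree $d$. We denote by $\varphi_{z,w}:\PP_1\to X$ the extension of $t\mapsto p_z(tw)$. These morphisms form a holomorphic family over the set where $p_z^{(d)}(w)\neq0$, and there $d=b\deg\varphi_{z,w}^*R$. In particular $b$ divides $d$.

Let $\lambda_l$ be a nonzero linear form on $\mathfrak a$ which vanishes on $\delta_l$. By \eqref{nilpotent} the $(h+1)$-st derivative of $p_z^{(d)}$ in the direction $\delta_l$ is zero. This means that $\lambda_l^{d-h}$ divides every coordinate of $p_z^{(d)}$. The $q+1$ forms $\lambda_l$ are pairwise independent, so that $(q+1)(d-h)\le d$. Equivalently,
$$
d-h\le\frac hq=\frac{br}{q}\le b\,.
$$
Both $d$ and $h$ are multiples of $b$. Hence either $d=h$, or $d=h+b$ and $q=r$. We fix a general point $z$ and exclude both possibilities.

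Suppose that $d=h$. Then $p_z^{(d)}(\delta_0)\neq0$ by \eqref{nilpotent}, and so the $\varphi_{z,w}$ form a holomorphic family for $w$ near $\delta_0$. The map $\varphi_{z,\delta_0}$ lifts to a line through $\pi_i(z)$ in a fiber of $\nu$. Since $\mu$ is \'etale, the nearby maps lift to nearby curves through $\pi_i(z)$. Their images under $\nu$ lie in a small ball and are therefore points. Differentiating at $t=0$, we see that $w(z)\in\mathcal F_i$ for all $w$ near $\delta_0$, and hence for all $w\in\mathfrak a$. But $\delta_q(z)$ is a nonzero vector of $\mathcal F_j$. This contradicts Lemma \ref{separation}.

Suppose now that $d=h+b$ and $q=r$. Then $d=(q+1)b$, and consequently
$$
p_z^{(d)}=(\lambda_0\lambda_1\cdots\lambda_q)^b\,c(z)
$$
for a regular map $c:Z^\circ\to\CC^N$ which is nonzero at our general point. Fix $w\in\mathfrak a$ with $\lambda_l(w)\neq0$ for all $l$. Then $\varphi_{z,w}(\infty)$ is the direction of $c(z)$. We claim that this direction is constant along the leaves of both $\mathcal F_i$ and $\mathcal F_j$.

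To see this put $\Psi:=\delta_0^{\,h}\Phi$. By the last assertion of Proposition \ref{translations}, the direction of $\Psi$ is constant along the leaves of $\mathcal F_i$. The function $\Psi(\exp(tw)z)$ is the value at $tw$ of the $h$-th derivative of $p_z$ in the direction $\delta_0$. It is thus a polynomial of degree at most $b$ in $t$. Since $h=qb$, the coefficient of $t^b$ is
$$
h!\,\lambda_0(w)^b\,\bigl(\lambda_1(\delta_0)\cdots\lambda_q(\delta_0)\bigr)^b\,c(z)\,,
$$
a nonzero multiple of $c(z)$. Let $z'$ be close to $z$ on the same local leaf of $\mathcal F_i$. The flow of $w$ maps leaves to leaves, so that
$$
\Psi(\exp(tw)z)\wedge\Psi(\exp(tw)z')=0
$$
for small $t$. The coefficient of $t^{2b}$ gives $c(z)\wedge c(z')=0$. This proves the claim for $\mathcal F_i$, and the same argument with $\delta_q$ in place of $\delta_0$ proves it for $\mathcal F_j$.

Write $\varphi:=\varphi_{z,w}$. Differentiating the family $\varphi_{z',w}$ with respect to $z'$, we associate to each $v\in T_zZ$ a section $\tilde v$ of $\varphi^*T_X$ with $\tilde v(0)=dg(v)$. By the claim, $\tilde v(\infty)=0$ for all $v$ in the $2k$-dimensional space $(\mathcal F_i\oplus\mathcal F_j)_z$. This space contains the nonzero vector $w(z)$. The section associated to $w(z)$ is $d\varphi(\partial/\partial t)$, which vanishes to order at least two at $\infty$. Extend $w(z)$ first to a basis of $(\mathcal F_i\oplus\mathcal F_j)_z$ and then to a basis of $T_zZ$. The wedge product of the associated sections is nonzero at $0$ and vanishes to order at least $2k+1$ at $\infty$. Thus
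$$
\deg\varphi^*(-K_X)\ge2k+1\,.
$$
On the other hand $\deg\varphi^*R=d/b=r+1$, whereas a line has degree $r$ with respect to $R$ and degree $k+1$ with respect to $-K_X$. Since $X$ has Picard number one,
$$
\deg\varphi^*(-K_X)=(k+1)\,\frac{r+1}{r}\,.
$$
Comparing the two formulas yields $rk\le k+1$. This is impossible, because $r\ge2$ and $k\ge2$ by Proposition \ref{translations}.\qed

\section{The space of surjective maps}

We can now prove the results which were stated in the introduction.

\medskip\noindent
{\it Proof of Theorem \ref{main}.}
Let $X\not\cong\PP_n$ and suppose that for some cover $\Gamma$ acts nontrivially on $\Sigma$. Propositions \ref{linear} and \ref{family} provide a family of cycles with $m\ge2$. We enlarge the cover so that its function field contains $\CC(\mathfrak X)$. The action remains nontrivial, since a section which does not come from $X$ still does not after it has been pulled back. By Lemma \ref{incidence} and Theorem \ref{vanishing}, however, every inertia group acts trivially. These groups generate $\Gamma$, and we have a contradiction.\qed

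\medskip\noindent
{\it Proof of Theorem \ref{component}.}
The map $a\mapsto a\circ f$ is injective because $f$ is surjective. By Theorem \ref{main} its differential at each point is an isomorphism onto the Zariski tangent space of $\Hol(Y,X)$. Since $\Aut(X)^\circ$ is smooth, the map is an isomorphism onto an open subspace.

To see that this subspace is closed, suppose that $a_l\circ f$ converges uniformly. By the surjectivity of $f$, the $a_l$ converge uniformly to a holomorphic map $a:X\to X$ which is homotopic to the identity. Such a map contracts no curve and has degree one. It is therefore an automorphism, and it lies in $\Aut(X)^\circ$.\qed

\begin{corollary}\label{equivariance}
Let a connected complex Lie group $G$ act holomorphically on $Y$. If $X\not\cong\PP_n$ and $f:Y\to X$ is surjective, then there is a unique holomorphic action of $G$ on $X$ for which $f$ is equivariant.
\end{corollary}

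\begin{proof}
The maps $f\circ u$, $u\in G$, lie in the component of $f$. By Theorem \ref{component} we have $f\circ u=\rho(u)\circ f$ for a unique $\rho(u)\in\Aut(X)^\circ$, which depends holomorphically on $u$. Uniqueness shows that $\rho$ is a homomorphism.
\end{proof}

For example, if $X\not\cong\PP_n$ is the image of an almost homogeneous variety, then it is almost homogeneous under the same group. If it is the image of a spherical variety, then it is spherical.

\subsection*{The role of the hypotheses}
None of the assumptions on $X$ can simply be omitted.

\medskip\noindent
{\bf Example.} The map $[z_0^2:\ldots:z_n^2]$ of $\PP_n$ onto itself belongs to a family of dimension $(n+1)\binom{n+2}{2}-1$, which exceeds $\dim\Aut(\PP_n)$. Taking products with an identity map gives Fano manifolds of higher Picard number for which Theorem \ref{component} fails. For a singular target of Picard number one, take the quadric cone $\PP(1,1,2)$ and
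$$
f_t:\PP_2\to\PP(1,1,2),\qquad [z_0:z_1:z_2]\mapsto[z_0:z_1:z_2^2+tz_0z_2]\,.
$$
The map $f_0$ is invariant under $z_2\mapsto-z_2$, whereas $f_t$ is not for $t\neq0$. So $f_t$ is not obtained from $f_0$ by an automorphism of the target.\qed

\medskip
The manifolds of higher Picard number for which Theorem \ref{main} fails remain to be classified. Our argument does not apply to them, since a branch divisor need not meet the cycles and need not be proportional to $-K_X$.

\end{document}
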